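\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Prb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\calF}{\mathcal F}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Kernel chains and optimal sample-based testing}
\author{Claude}
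\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal exponent in the simulation of constant-query property
testers by sample-based testers over finite alphabets. Suppose that a possibly
adaptive $q$-query tester rejects positive inputs with probability at most
$\gamma$ and far inputs with probability at least $\delta$. We give an explicit
integer $c=c(q,\gamma,\delta)$ such that $O(n^{1-1/c})$ samples always suffice,
and we show that no smaller exponent is valid, even for nonadaptive testers.
For $\gamma=1/3$, $\delta=2/3$ and $q\ge3$, the answer is $c=2q-3$. The proof
uses a whole chain of kernels at once, and reduces the problem to covering the
edges of a path by sets of $q$ vertices.

We also disprove the conjecture of Fischer, Lachish, and Vasudev that one-sided
testers can be simulated with $O(n^{1-1/q})$ samples. It fails for detection
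probability $2/3$ over a five-letter alphabet, and for every detection
probability below $1/2$ over the binary alphabet.
\end{abstract}

\maketitle

\section{Introduction}

Kernels are the standard device for replacing queries by random samples. A
local algorithm may query a few coordinates very often, and a sample will miss
them. One therefore places these coordinates in a small \emph{kernel} $K$, tries
every assignment to $K$, and uses the sample only for the \emph{petals}
$Q\setminus K$ of the query sets $Q$ \cite{FLV,GL,DGL}. The petals must be
spread well enough to survive a union bound over the assignments.

Goldberg, Gur, and Saraogi \cite{GGS1} showed how to find such a kernel, and
Carenini \cite{Car} sharpened their method through the notion of ranked
spreadness. Both arguments consider $c$ nested candidates, show that a query
set of size $q$ is badly spread for at most $q$ of them, and select one by
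averaging. This is wasteful in two respects. A query set sees only the part of
the kernel that it meets, so it may need a smaller union bound. Moreover, the
uniform average over the candidates need not be the best one.

In this work we keep the entire \emph{kernel chain} and remove both losses. The
resulting exponent turns out to be exact.

\subsection{The kernel-chain method}

The method has three parts. The first is a \emph{uniform concentration
theorem}. For a chain $K_0\subseteq\dots\subseteq K_c$, the contribution of a
query set can be estimated simultaneously for all assignments to $K_j$, unless
the set is badly spread at both $K_{j-1}$ and $K_j$. If we regard the kernels
as the vertices of a path, a query set thus obstructs only the \emph{edges}
spanned by a set of at most $q$ vertices.

The second is a \emph{hybrid argument}. If a far input and a positive input
look alike on the sample, we splice them together at each kernel in turn. Every
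hybrid is still far, so every edge of the path must be obstructed by a
substantial part of the accepting mass.

The third is the exact solution of the resulting \emph{covering problem} on the
path. Its dual solution gives the simulation, and its primal solution gives a
tester that cannot be simulated with fewer samples.

\subsection{Application to sample-based testing}

Sample-based testers were introduced by Goldreich, Goldwasser, and Ron
\cite{GGR} and studied in depth by Goldreich and Ron \cite{GR}. Fischer,
Lachish, and Vasudev \cite{FLV} showed that nonadaptive $q$-query testers can
be simulated at a sampling density $n^{-\Omega_q(1)}$. They conjectured that
$n^{-1/q}$ is the right density, at least for one-sided testers. Dall'Agnol,
Gur, and Lachish \cite{DGL} obtained $n^{-1/O(q^2\log^2q)}$ for adaptive robust
local algorithms, showed that $n^{-1/o(q)}$ is impossible, and asked for the
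optimal bound.

Two recent results are closest to ours. For nonadaptive testers with rejection
probabilities $\gamma$ and $\delta$, Carenini \cite{Car} obtained density
$O(n^{-1/c})$ with $c=\lfloor q/(\delta-\gamma)\rfloor+1$, which is $3q+1$ in
the standard case. Goldberg, Gur, and Saraogi \cite{GGS2} then treated adaptive
relaxed decoders. In the standard case their bound corresponds to
$c=(2+\eta)q$, for any fixed $\eta>0$, up to a logarithmic factor.

Call $T$ an \emph{$(\eps,\gamma,\delta)$-tester} for $\Pi\subseteq\Sigma^n$ if
it rejects each word of $\Pi$ with probability at most $\gamma$, and each
$\eps$-far word with probability at least $\delta$. An \emph{$\eps$-tester} is
an $(\eps,1/3,2/3)$-tester. For $0\le\gamma<\delta<1$, put
\begin{equation}\label{eq:c}
  g=\frac{\delta-\gamma}{1-\gamma},
  \qquad
  c_q(g)=\max\left\{\left\lfloor\frac{b(q-1)+1}{a}\right\rfloor:
  a,b\in\Z_{>0},\ \frac ab>g\right\}.
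\end{equation}
Taking $a=b=1$ gives $c_q(g)\ge q$. For $q\ge2$, the integer $c_q(g)$ is either
$\lceil(q-1)/g\rceil$ or $\lceil(q-1)/g\rceil-1$. It is always strictly smaller
than $\lfloor q/(\delta-\gamma)\rfloor+1$.

\begin{theorem}[Optimal query-to-sample conversion]\label{thm:upper}
Fix a finite alphabet $\Sigma$, an integer $q\ge1$, and numbers
$0\le\gamma<\delta<1$ and $0<\eps'<\eps\le1$. If $\Pi\subseteq\Sigma^n$ has a
possibly adaptive $q$-query $(\eps',\gamma,\delta)$-tester $T$, then it has a
sample-based $\eps$-tester with expected sample complexity
$O\bigl(n^{1-1/c_q(g)}\bigr)$. If $T$ is nonadaptive and $\gamma=0$, the new
tester is one-sided.
\end{theorem}

The implied constant depends only on the fixed parameters. Unlike the constant
in \cite{Car}, it is exponential in $q$ and depends on $\eps-\eps'$, so our
results concern constant query complexity. The theorem holds for all robust
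local algorithms (Theorem~\ref{thm:robust}).

The results of \cite{Car} are stated for the average number $d$ of queries, and
require $c>d/(\delta-\gamma)$. We improve this form as well.

\begin{corollary}\label{cor:values}
The sample complexity in Theorem~\ref{thm:upper} is $O(n^{1-1/c})$ with
\begin{enumerate}[label=\textup{(\roman*)}]
\item $c=2q-3$, if $(\gamma,\delta)=(1/3,2/3)$ and $q\ge3$;
\item $c=\max\{q,\lfloor3q/2\rfloor-2\}$, if $(\gamma,\delta)=(0,2/3)$;
\item any positive integer $c>d/(\delta-\gamma)-1$, if the bound $q$ is replaced
by the assumption that $T$ makes at most $d$ queries in expectation on every
input.
\end{enumerate}
\end{corollary}

\subsection{Lower bounds}

Our second result shows that Theorem~\ref{thm:upper} has the right exponent for
every $q\ge2$, $\gamma$ and $\delta$. (For $q=1$ it uses $O(1)$ samples.)

\begin{theorem}[Exact lower bound]\label{thm:lower}
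Let $q\ge2$, $0\le\gamma<\delta<1$, $g<\eps'<\eps<1$ and $\eta>0$, and put
$c=c_q(g/\eps')$. There is a finite alphabet $\Sigma$ such that, for infinitely
many $n$, some $\Pi\subseteq\Sigma^n$ has a nonadaptive $q$-query
$(\eps',\gamma,\delta)$-tester, while every sample-based $\eps$-tester for
$\Pi$ has expected sample complexity at least $n^{1-1/c-\eta}$.
\end{theorem}

The maximum in \eqref{eq:c} is attained by a fraction strictly larger than $g$.
Hence $c_q(g/\eps')=c_q(g)$ as soon as $\eps'$ is close enough to $1$. In
particular, for one-sided testers with detection probability $2/3$, the
conjectured bound $O(n^{1-1/q})$ holds for all alphabets and all $\eps'<\eps$
if and only if $q\le5$.

Theorem~\ref{thm:lower} uses large alphabets and large proximity parameters,
whereas \cite{FLV,Car} take $\eps'=\eps/2$. A second construction handles
arbitrary proximity parameters over small alphabets.

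\begin{theorem}[Fixed alphabet and proximity]\label{thm:fixed}
Let $P$ be a prime and $\sigma=1-1/P$. Let $0\le\gamma<\delta<1$ satisfy
$g<\sigma$, and let $0<\eps'\le\eps<\sigma$ and $\eta>0$. For every sufficiently
large $q$ and infinitely many $n$, some $\Pi\subseteq\Z_P^n$ has a nonadaptive
$q$-query $(\eps',\gamma,\delta)$-tester, while every sample-based
$\eps$-tester for $\Pi$ has expected sample complexity at least
$n^{1-(1+\eta)g/(\sigma q)}$.
\end{theorem}

Letting $P$ grow, we see that $c_q(g)\sim q/g$ is asymptotically optimal for
\emph{every} fixed pair $0<\eps'<\eps<1$. Taking $\gamma=0$, $\delta=2/3$ and
$P=5$ disproves the conjecture of \cite{FLV} with $\eps'=\eps/2$. Taking $P=2$
disproves it for Boolean properties whenever $\delta<1/2$. We do not determine
the exact exponent for a prescribed alphabet and prescribed $\eps',\eps$. Over
$\Z_P$, our bounds on $c$ differ asymptotically by the factor $1-1/P$.

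Finally, nonadaptivity is needed in the last sentence of
Theorem~\ref{thm:upper}. Preserving one-sidedness for adaptive testers can cost
$\Omega(n^{1-2^{3-q}})$ samples (Proposition~\ref{prop:adaptive}).

\subsection{Relaxed locally decodable codes}

A $q$-query relaxed decoder \cite{BGHSV} for $C:\{0,1\}^m\to\{0,1\}^n$ receives
an index $i$. On $C(u)$ it outputs $u_i$ with probability at least $2/3$. On
every word within a constant relative radius of $C(u)$, it outputs $u_i$ or
$\bot$ with probability at least $2/3$. The bound of \cite{GGS2} is
$n=\Omega_\eta\bigl(q^{-2}(m/\log m)^{1+1/((2+\eta)q)}\bigr)$. It also applies
to growing $q$. For fixed $q$ we obtain a larger exponent.

\begin{corollary}\label{cor:rldc}
For fixed $q\ge3$, every code with a possibly adaptive $q$-query relaxed
decoder satisfies $n=\Omega\bigl(m^{1+1/(2q-4)}\bigr)$.
\end{corollary}

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:path} solves the
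covering problem, and Section~\ref{sec:chain} constructs the kernel chain and
proves uniform concentration. Section~\ref{sec:simulation} contains the
simulation and its corollaries, and Section~\ref{sec:lower} the lower bounds.

\section{Preliminaries}\label{sec:prelim}

We write $\dist$ for normalized Hamming distance, and call $x$
\emph{$\eps$-far} from $\Pi$ if $\dist(x,\Pi)>\eps$. A \emph{$p$-sampling}
algorithm sees $(W,x|_W)$, where $W\sim\Bin([n],p)$ contains each coordinate
independently with probability $p$. Its expected sample complexity is $pn$, and
its running time is unrestricted. A tester is \emph{one-sided} if it never
rejects a word of $\Pi$.

A $q$-query algorithm $T$ is a distribution on decision trees of depth at most
$q$. Let $r_T(z)$ be its rejection probability on $z$. As in \cite{DGL}, we
handle adaptivity by considering all branches together. For $Q\subseteq[n]$,
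let $w(Q)$ be the probability that the tree has a branch whose set of queries
is exactly $Q$. Let $f_Q(z)$ be the probability that, on input $z$, the
algorithm queries exactly $Q$ and accepts. Then $f_Q(z)$ depends only on
$z|_Q$, and
\begin{equation}\label{eq:flat}
  0\le f_Q(z)\le w(Q),\qquad
  \sum_Qf_Q(z)=1-r_T(z),\qquad
  \sum_Q|Q|\,w(Q)\le M:=q|\Sigma|^q.
\end{equation}
Only sets with $|Q|\le q$ contribute. If $T$ is nonadaptive and $r_T(y)=0$,
then $f_Q(y)=w(Q)$ for every $Q$.

We need the weighted form of Janson's lower-tail inequality; see
\cite[Theorem~2.14]{JLR} and \cite[Lemma~2.2]{Car}.

\begin{lemma}[Weighted Janson]\label{lem:janson}
Let $(A_i)$ be a finite indexed family of subsets of $[n]$, let $a_i\ge0$, and
let $W\sim\Bin([n],p)$. Put $X=\sum_ia_i\one_{\{A_i\subseteq W\}}$, and suppose
that
$$
  \sum_{(i,j):\,A_i\cap A_j\ne\emptyset}a_ia_j\,p^{|A_i\cup A_j|}\le\Delta,
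$$
where the sum includes the diagonal. Then $\Var X\le\Delta$, and
$\Prb[X\le\E X-t]\le\exp(-t^2/(2\Delta))$ for every $t>0$.
\end{lemma}

\section{Covering a path}\label{sec:path}

For a set $U$ of integers, let $e(U)=\{j:j-1\in U\text{ and }j\in U\}$. This is
the set of edges that $U$ spans in the path on $\Z$. The next lemma explains
formula \eqref{eq:c}. The function $\psi$ in its proof is Gomory's
mixed-integer cut function \cite{GJ}.

\begin{lemma}[Path covering]\label{lem:path}
Let $q\ge1$, $0<g<1$ and $c=c_q(g)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a probability vector $(\lambda_1,\dots,\lambda_c)$ with
$\lambda_c\ge1/(c+1)$ such that $\sum_{j\in e(U)}\lambda_j\le g$ for every
$U\subseteq\{0,\dots,c\}$ with $|U|\le q$.
\item There is a random set $S\subseteq\{0,\dots,c-1\}$ with $|S|\le q$ such
that $\Prb[j\in e(S)]>g$ for every $j\in[c-1]$.
\end{enumerate}
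\end{lemma}

\begin{proof}
(i) Put $m=c+1$. Choose $b\in[m-1]$, $s\in\{0,1\}$ and an integer $a\ge0$ with
$$
  b(q-1)+s=am.
$$
This is possible with $s=1$ if $\gcd(q-1,m)=1$, and otherwise with $s=0$ and
$b=m/\gcd(q-1,m)$. We have $a/b\le g$, since otherwise \eqref{eq:c} would give
$c\ge m$.

Define $\psi$ on $\Z_m$ by
$$
  \psi(u)=\min\Bigl\{u,\ \frac{b(m-u)}{m-b}\Bigr\}\qquad(0\le u<m).
$$
This is the least cost of walking from $0$ to $u$ around the cycle, when a
forward step costs $1$ and a backward step costs $b/(m-b)$. Hence $\psi$ is
subadditive. The minimum equals its first term for $u\le b$ and its second term
for $u\ge b$. Checking these two ranges gives $\psi(u)+\psi(b-u)=b$ for all
$u$.

Set $\lambda_j=\bigl(\psi(jb)+\psi(-jb)\bigr)/(bm)$. Since
$\psi(-ib)+\psi((i+1)b)=b$ for every $i$, we obtain, for $0\le u\le v\le c$,
\begin{equation}\label{eq:interval}
  bm\sum_{j=u+1}^v\lambda_j=b(v-u+1)-\psi(-ub)-\psi((v+1)b).
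\end{equation}
The case $u=0$, $v=c$ shows that $\sum_j\lambda_j=1$. Also
$\lambda_c\ge\psi(b)/(bm)=1/m$.

By enlarging $U$, assume that $|U|=q$. Sum \eqref{eq:interval} over the maximal
intervals of $U$. The arguments of $\psi$ add up to $bq\equiv b-s\pmod m$, so
subadditivity gives
$$
  bm\sum_{j\in e(U)}\lambda_j\le bq-\psi(b-s)=b(q-1)+s=am.
$$
Thus the sum is at most $a/b\le g$.

(ii) If $c=q$, take $S=\{0,\dots,c-1\}$. Otherwise $c>q\ge2$. Choose $a/b>g$
with $ac\le b(q-1)+1$. Pick one of the $b$ intervals $[i(q-1),(i+1)(q-1)]$,
$0\le i<b$, uniformly, and let $S$ consist of the residues modulo $c$ of its
$q$ integers. For $j\in[c-1]$, each of the $a$ pairs $\{j-1+tc,j+tc\}$,
$0\le t<a$, lies in one of these intervals. No two lie in the same interval,
because $q<c$. Hence $\Prb[j\in e(S)]\ge a/b$.
\end{proof}

\section{Kernel chains and uniform concentration}\label{sec:chain}

Fix a $q$-query algorithm $T$, an integer $c\ge1$ and a radius $\rho\in(0,1]$.
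Put $k=n^{1/c}$ and $\mu(i)=\sum_{Q\ni i}w(Q)$, and define
$$
  K_j=\Bigl\{i\in[n]:\mu(i)>\frac{2M}{\rho k^j}\Bigr\}\quad(0\le j\le c),
  \qquad K_{c+1}=[n].
$$
These sets increase with $j$. By \eqref{eq:flat}, $|K_j|\le\rho k^j/2$ for
$j\le c$. In particular, $K_0=\emptyset$ and $|K_c|\le\rho n/2$. The
\emph{level} of a coordinate is the least $j$ for which it lies in $K_j$.

\begin{definition}[Open and blocked sets]
Let $U(Q)$ be the set of $s\in\{0,\dots,c\}$ for which there is $r\ge1$ such
that at least $r$ elements of $Q$ have level in $(s,s+r]$. For $j\in[c]$, the
set $Q$ is \emph{blocked at $j$} if $j\in e(U(Q))$, and \emph{open at $j$}
otherwise.
\end{definition}

Parts (i) and (ii) below are the interval-packing and ranked-spreadness steps of
\cite{Car}, which build on \cite{GGS1}. Part (iii) lets us pass from vertices to
edges.

\begin{lemma}\label{lem:chain}
Every $Q\subseteq[n]$ has the following properties.
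\begin{enumerate}[label=\textup{(\roman*)}]
\item $|U(Q)|\le|Q|$.
\item Let $s\in\{0,\dots,c\}\setminus U(Q)$, and list $Q\setminus K_s$ as
$i_1,i_2,\dots$ in nondecreasing order of level. Then $i_r$ has level greater
than $s+r$, and $\mu(i_r)\le2M/(\rho k^{s+r})$.
\item If $Q$ is open at $j$, there is $s\in\{j-1,j\}\setminus U(Q)$ with
$Q\setminus K_j=Q\setminus K_s$.
\item If $Q$ is open at $c$, then $|Q\setminus K_c|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take the least $s\in U(Q)$ and a corresponding $r$. Charge the at most
$r$ elements of $U(Q)\cap[s,s+r)$ to distinct elements of $Q$ with level in
$(s,s+r]$. Continue with the least element of $U(Q)$ that is at least $s+r$.
The ranges of levels used are disjoint, so no element is charged twice.

For (ii), if $i_r$ had level at most $s+r$, then $i_1,\dots,i_r$ would show that
$s\in U(Q)$. Hence $s+r\le c$ and $i_r\notin K_{s+r}$.

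For (iii), take $s=j$ if $j\notin U(Q)$. Otherwise $j-1\notin U(Q)$. By (ii),
$Q$ then has no element of level $j$, and we take $s=j-1$.

For (iv), take $s\ge c-1$ from (iii). Levels are at most $c+1$, so (ii) gives
$|Q\setminus K_s|\le c-s\le1$.
\end{proof}

For $z\in\Sigma^n$ and $W\sim\Bin([n],p)$, define the open accepting mass and
its estimator by
$$
  F_j(z)=\sum_{Q\text{ open at }j}f_Q(z),\qquad
  \widehat F_j(z)=\sum_{Q\text{ open at }j}
  f_Q(z)\,p^{-|Q\setminus K_j|}\one_{\{Q\setminus K_j\subseteq W\}}.
$$
Note that $\widehat F_j(z)$ depends on $z$ only through $z|_{K_j\cup W}$.

\begin{theorem}[Uniform concentration]\label{thm:conc}
For every $\eta>0$ there is $\alpha=\alpha(q,|\Sigma|,c,\rho,\eta)$ with the
following property. If $p=\alpha/k\le1$ and $x\in\Sigma^n$, then with
probability at least $5/6$,
\begin{equation}\label{eq:uniform}
  |\widehat F_j(z)-F_j(z)|\le\eta
  \quad\text{for all $j\in[c]$ and all $z$ that agree with $x$ outside $K_j$.}
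\end{equation}
\end{theorem}

\begin{proof}
Fix $j$. Split the sets open at $j$ into two families according to a choice of
$s\in\{j-1,j\}$ in Lemma~\ref{lem:chain}(iii). Let $\calF$ be the family
belonging to $s$. For a vector $\phi=(\phi_Q)_{Q\in\calF}$ with
$0\le\phi_Q\le w(Q)$, put
$$
  X(\phi)=\sum_{Q\in\calF}\phi_Q\,p^{-|Q\setminus K_s|}
  \one_{\{Q\setminus K_s\subseteq W\}},
  \qquad\text{so that}\qquad \E X(\phi)=\sum_{Q\in\calF}\phi_Q.
$$

We bound the dependency sum as in \cite{Car}. Fix $Q\in\calF$, with petal
$Q\setminus K_s=\{i_1,i_2,\dots\}$ ordered as in Lemma~\ref{lem:chain}(ii). If
the petal of $Q'$ meets that of $Q$, let $r$ be the largest index with
$i_r\in Q'$. The two petals share at most $r$ elements, and the sets $Q'$ with a
given $r$ have total weight at most $\mu(i_r)$. For $\alpha>1$, the dependency
sum of $X(\phi)$ is therefore at most
$$
  \sum_{Q\ne\emptyset}w(Q)\sum_{r\ge1}\frac{2M}{\rho k^{s+r}}\,p^{-r}
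  \le\beta k^{-s},
  \qquad\text{where }\beta=\frac{2M^2}{\rho(\alpha-1)}.
$$

A set in $\calF$ meets $K_j$ only inside $K_s$. Thus, as $z$ ranges over the
words that agree with $x$ outside $K_j$, the vector $f=(f_Q(z))_{Q\in\calF}$
takes at most $|\Sigma|^{k^s}$ values. Apply the lower tail of
Lemma~\ref{lem:janson} to each such $f$ and to each $w-f$, and apply
Chebyshev's inequality to the single vector $w$. Outside an event of
probability at most
\begin{equation}\label{eq:failure}
  2|\Sigma|^{k^s}\exp\Bigl(-\frac{\eta^2k^s}{32\beta}\Bigr)
  +\frac{16\beta}{\eta^2},
\end{equation}
no $X(f)$ or $X(w-f)$ falls more than $\eta/4$ below its mean, and $X(w)$ is
within $\eta/4$ of its mean. Since $X(f)=X(w)-X(w-f)$, every $X(f)$ is then
within $\eta/2$ of its mean.

As $\alpha\to\infty$, the bound \eqref{eq:failure} tends to zero uniformly in
$k^s\ge1$. Choose $\alpha$ so that it is at most $1/(12c)$. A union bound over
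the $2c$ pairs $(j,s)$ completes the proof.
\end{proof}

\section{Sample-based simulation}\label{sec:simulation}

Fix $0\le\gamma<\delta<1$ and $\rho\in(0,1]$. Say that $x$ is \emph{robustly
rejected} if $r_T(z)\ge\delta$ whenever $\dist(x,z)\le\rho$. We prove the
following general form of Theorem~\ref{thm:upper}.

\begin{theorem}[Robust local algorithms]\label{thm:robust}
For every $q$-query algorithm $T$ on $\Sigma^n$ there is a $p$-sampling
algorithm, with $p=O(n^{-1/c_q(g)})$ independent of $T$, that accepts every $x$
with $r_T(x)\le\gamma$ and rejects every robustly rejected $x$, each with
probability at least $2/3$. If $T$ is nonadaptive and $\gamma=0$, it accepts
the former inputs with probability $1$.
\end{theorem}

We may assume that $n$ is large, since otherwise we can take $p=1$.

\subsection{The hybrid argument}

Keep the notation of Section~\ref{sec:chain}, with $c$ arbitrary for now. Let
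$$
  B_j(y)=\sum_{Q\text{ blocked at }j}f_Q(y)=1-r_T(y)-F_j(y).
$$
We count only the accepting mass of a positive input, as is also done in
\cite{GGS2}. This is why $g$ appears in place of $\delta-\gamma$.

\begin{lemma}\label{lem:hybrid}
Let $\eta>0$ and $\kappa=(\rho/4)^q$. There is a $p$-sampling algorithm with
$p=O(n^{-1/c})$ that has the acceptance guarantees of
Theorem~\ref{thm:robust} and the following property. If it accepts some
robustly rejected input with probability greater than $1/3$, then there is a
word $y$ with $r_T(y)\le\gamma$ such that, for $G=\delta-r_T(y)$,
\begin{equation}\label{eq:blocked}
  B_j(y)\ge G-2\eta\quad(j\in[c]),
  \qquad
  (1-\kappa)B_c(y)\ge G-2\eta.
\end{equation}
\end{lemma}

\begin{proof}
Take $p$ from Theorem~\ref{thm:conc}. Call $W$ \emph{accurate at $y$} if
$|\widehat F_j(y)-F_j(y)|\le\eta$ for all $j$. For each fixed $y$, this has
probability at least $5/6$. The algorithm accepts $(W,x|_W)$ if and only if
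there is a word $y$ such that
\begin{equation}\label{eq:rule}
  r_T(y)\le\gamma,\qquad y|_W=x|_W,\qquad W\text{ is accurate at }y.
\end{equation}
Taking $y=x$ gives the acceptance guarantee.

If $T$ is nonadaptive and $\gamma=0$, we drop the accuracy condition from the
rule, so that inputs with $r_T(x)=0$ are always accepted. In this case
$f_Q(y)=w(Q)$ whenever $r_T(y)=0$. Accuracy is therefore the same event for all
such $y$, and it fails with probability at most $1/6$.

Suppose that a robustly rejected $x$ is accepted with probability greater than
$1/3$. In either case there are $W$ and $y$ satisfying both \eqref{eq:uniform}
and \eqref{eq:rule}. Let $z_j$ agree with $y$ on $K_j$ and with $x$ elsewhere.
Then $z_j$ and $y$ agree on $K_j\cup W$, so
$\widehat F_j(z_j)=\widehat F_j(y)$. It follows that
\begin{equation}\label{eq:transfer}
  F_j(z_j)\ge F_j(y)-2\eta.
\end{equation}
Since $\dist(x,z_j)\le\rho$, we have $F_j(z_j)\le1-r_T(z_j)\le1-\delta$.
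Together with \eqref{eq:transfer}, this gives $B_j(y)\ge G-2\eta$.

For the second inequality, let $R$ be a uniformly random subset of $[n]$ of
size $\lfloor\rho n/2\rfloor$. Let $z$ agree with $y$ on $K_c\cup R$ and with
$x$ elsewhere, so that $\dist(x,z)\le\rho$. If $Q$ is open at $c$, then at most
one of its elements lies outside $K_c$, by Lemma~\ref{lem:chain}(iv). Hence,
with $\theta=|R|/n$,
$$
  \E F_c(z)=(1-\theta)F_c(z_c)+\theta F_c(y)\ge F_c(y)-2\eta.
$$
Any set of size at most $q$ is contained in $R$ with probability at least
$\kappa$, for large $n$. Thus $\E B_c(z)\ge\kappa B_c(y)$. Adding the two
bounds gives
$$
  1-\delta\ge\E\bigl[1-r_T(z)\bigr]\ge1-r_T(y)-(1-\kappa)B_c(y)-2\eta.
  \qedhere
$$
\end{proof}

The factor $1-\kappa$ settles the cases in which the covering problem is
exactly tight. These include the standard case $g=1/2$.

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
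Apply Lemma~\ref{lem:hybrid} with $c=c_q(g)$ and
$\eta=\kappa(\delta-\gamma)/(5(c+1))$. If the rejection guarantee fails, we
obtain $y$ satisfying \eqref{eq:blocked}, and $G\ge\delta-\gamma>2\eta$. Take
$\lambda$ from Lemma~\ref{lem:path}(i). Since $|U(Q)|\le q$,
$$
  \sum_j\lambda_jB_j(y)=\sum_Qf_Q(y)\sum_{j\in e(U(Q))}\lambda_j
  \le g\,(1-r_T(y))\le G.
$$
The last inequality is equivalent to $r_T(y)\le\gamma$. On the other hand,
\eqref{eq:blocked} gives $B_c(y)\ge(1+\kappa)(G-2\eta)$, and so
$$
  \sum_j\lambda_jB_j(y)\ge(1+\kappa\lambda_c)(G-2\eta)
  \ge G+\kappa\lambda_cG-4\eta\ge G+\eta.
$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
With $\rho=\eps-\eps'$, every $\eps$-far word is robustly rejected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
For (i), we have $g=1/2$, and $a/b>1/2$ means $b\le2a-1$. The quotient in
\eqref{eq:c} is then at most $2(q-1)-(q-2)/a$, with equality for $b=2a-1$. For
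$q\ge3$, its largest integer part is $2q-3$.

For (ii), we have $g=2/3$ and $2b\le3a-1$. The quotient is at most
$3(q-1)/2-(q-3)/(2a)$, with equality attainable for odd $a$. This gives
$c_q(g)=q$ for $q\le3$. For $q\ge4$ it gives
$\lceil3(q-1)/2\rceil-1=\lfloor3q/2\rfloor-2\ge q$.

For (iii), make $T$ accept whenever it would use more than $q$ queries. This
lowers each rejection probability by at most $d/q$ and preserves
nonadaptivity. Taking $q$ to be a large constant, we may assume that $T$ makes
at most $q$ queries and still $(c+1)(\delta-\gamma)>d$. A nonempty $Q$ is
blocked at no more than $|Q|-1$ indices, and the empty set is never blocked.
Hence, for every $y$,
$$
  \sum_{j=1}^cB_j(y)\le\sum_{Q\ne\emptyset}(|Q|-1)f_Q(y)\le d-B_1(y).
$$
Now \eqref{eq:blocked} would imply $(c+1)(\delta-\gamma-2\eta)\le d$, which is
false for small $\eta$. So Lemma~\ref{lem:hybrid}, with $\rho=\eps-\eps'$,
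gives the required tester.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rldc}]
For each $i$, regard output $1$ of the decoder as acceptance and any other
output as rejection. If $u_i=1$, then $C(u)$ is rejected with probability at
most $1/3$. If $u_i=0$, it is robustly rejected with $\delta=2/3$. By
Theorem~\ref{thm:robust}, each $u_i$ can be recovered with probability at least
$2/3$ from a sample of density $p=O(n^{-1/(2q-3)})$.

We finish as in \cite{GGS2}. For uniform $u$, Fano's inequality shows that
$(W,C(u)|_W)$ carries $\Omega(m)$ bits of information about $u$. It carries at
most $pn$ bits, since $W$ is independent of $u$. Hence $m=O(n^{1-1/(2q-3)})$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

For Theorems~\ref{thm:lower} and~\ref{thm:fixed}, it suffices to construct
nonadaptive $(\eps',0,g)$-testers. Indeed, rejecting outright with probability
$\gamma$, and otherwise running such a tester, gives an
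$(\eps',\gamma,\delta)$-tester. Both properties will be linear, and we use the
following standard observation.

\begin{lemma}\label{lem:coset}
Let $\Sigma$ be a finite abelian group, $\Pi$ a subgroup of $\Sigma^n$, and
$\Pi'$ a coset of $\Pi$ in which every word has more than $\eps n$ nonzero
coordinates. Suppose that, with probability greater than $2/3$, some word of
$\Pi'$ vanishes on $W\sim\Bin([n],p)$. Then $\Pi$ has no $p'$-sampling
$\eps$-tester with $p'\le p$.
\end{lemma}

\begin{proof}
Every word of $\Pi'$ is $\eps$-far from $\Pi$, and the hypothesis persists when
$p$ decreases. If $h\in\Pi'$ vanishes on $W$, then $y\mapsto y+h$ is a
bijection $\Pi\to\Pi'$ that preserves $y|_W$. So the samples of uniform words
from $\Pi$ and from $\Pi'$ are at total variation distance less than $1/3$.
\end{proof}

\subsection{The exact exponent}

The first construction iterates Shamir's secret sharing \cite{Sha} along a
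forest. Iterated encodings with a secret-sharing property were used for other
testing lower bounds in \cite{BFLR}.

Let $W$ be a set of vertices in a rooted forest in which every non-leaf has $k$
children, and let $D\ge2$. Working upwards, call a vertex \emph{exposed} if it
lies in $W$ or has at least $D$ exposed children.

\begin{lemma}\label{lem:exposed}
If $W$ is a sample of density $p\le(2k)^{-D/(D-1)}$, then each vertex is exposed
with probability at most $2p$.
\end{lemma}

\begin{proof}
The children of a vertex are exposed independently. By induction on the height,
the probability is at most $p+(2kp)^D\le2p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Note that $c\ge q\ge2$. Choose an integer $D\ge1+1/\eta$, and a finite field
$\F$ with $|\F|>D+1$ and $\bigl(1-D/(|\F|-1)\bigr)^{c-1}>\eps$. Let $\Sigma$ be
the set of polynomials over $\F$ of degree less than $D$.

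Let $k$ be a large multiple of $|\F|-1$. The coordinates are the vertices of a
forest with $k$ roots, in which every non-leaf has $k$ children and all leaves
have depth $c-1$. Thus $n=k+\dots+k^c$, and at most a $1/k$ fraction of the
vertices are non-leaves. Give each non-root $u$ a label
$a(u)\in\F\setminus\{0\}$, using each label equally often among the children of
any vertex. Let $\Pi$ consist of the words $x$ satisfying the constraints
$$
  x_v(0)=0\quad\text{for each root }v,
  \qquad
  x_u(0)=x_v(a(u))\quad\text{for each child $u$ of each $v$}.
$$
Let $\Pi'$ be the coset obtained by requiring $x_v(0)=1$ at the roots instead.

\emph{The tester.}
Apply Lemma~\ref{lem:path}(ii) with $g/\eps'$ in place of $g$. We obtain $S$
and $g'>g/\eps'$ such that $\Prb[j\in e(S)]\ge g'$ for all $j\in[c-1]$. In
particular, $\Prb[0\in S]\ge g'$. The tester chooses a uniform root-to-leaf
path and reads the vertices whose depths lie in $S$. It rejects if it sees a
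violated constraint. Each constraint on the chosen path is checked with
probability at least $g'$.

Suppose that a fraction $\theta$ of the paths contain a violated constraint.
Repair $x$ from the roots downwards by resetting constant terms. A leaf changes
only if its path contained a violation, so $\dist(x,\Pi)\le\theta+1/k$. An
$\eps'$-far word is therefore rejected with probability at least
$g'(\eps'-1/k)\ge g$, for large $k$.

\emph{Distance.}
Let $x\in\Pi'$. If $x_v(0)\ne0$, then $x_v$ has fewer than $D$ zeros. Hence at
least a fraction $1-D/(|\F|-1)$ of the children $u$ of $v$ have $x_u(0)\ne0$.
By the choice of $\F$, the word $x$ has more than $\eps n$ nonzero coordinates
when $k$ is large.

\emph{Indistinguishability.}
Put $p=(2k)^{-D/(D-1)}$. By Lemma~\ref{lem:exposed}, some root is exposed with
probability at most $2kp=o(1)$. Suppose that none is. We construct $h\in\Pi'$
from the roots downwards, ensuring that the constant term prescribed at every
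exposed vertex is $0$.

At an exposed vertex, take the zero polynomial. An unexposed vertex has at most
$D-1$ exposed children. By interpolation, choose for it a polynomial that has
the prescribed constant term and vanishes at their labels. The resulting word
$h$ vanishes on $W$.

By Lemma~\ref{lem:coset}, every sample-based $\eps$-tester has density greater
than $p$. Since $k\le n^{1/c}$, we have $p\ge n^{-1/c-\eta}$ for large $k$.
\end{proof}

\subsection{Fixed alphabet and proximity}

In the preceding construction the rejection probability is only proportional to
the distance. To allow small $\eps'$, we amplify it by walks on expanders, in
the spirit of \cite{Din}.

A \emph{labelling} of a graph is a function $\zeta$ from directed edges to
$\Z_P$ with $\zeta(v,u)=-\zeta(u,v)$. For a function $\phi$ from vertices to
$\Z_P$, its \emph{coboundary} is the labelling
$\partial\phi(u,v)=\phi(v)-\phi(u)$. Eigenvalues of a regular graph refer to
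its random-walk operator. The next lemma is a version of the familiar spectral
argument for unique games on expanders; compare \cite{AKKSTV}.

\begin{lemma}[Walk test]\label{lem:walk}
Let a regular graph have second eigenvalue at most $1/2$. Let $\zeta$ be a
labelling that differs from every coboundary on at least a fraction $\theta$ of
the edges. Take an $\ell$-step lazy random walk from a uniform vertex $u$,
ending at $v$. For every $\phi$, the sum of $\zeta$ along the walk equals
$\phi(v)-\phi(u)$ with probability at most
$1/P+\bigl(1-\theta^2/(8P^2)\bigr)^\ell$.
\end{lemma}

\begin{proof}
Put $\omega=e^{2\pi i/P}$. For $s\in\Z_P$, let
$(A_sf)(u)=\E_{v\sim u}\,\omega^{s\zeta(u,v)}f(v)$. This operator is Hermitian
and has norm at most $1$. The probability in question equals
$$
  \frac1P\sum_{s\in\Z_P}
  \Bigl\langle\Bigl(\frac{I+A_s}2\Bigr)^{\!\ell}\omega^{-s\phi},\
  \omega^{-s\phi}\Bigr\rangle,
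$$
where the inner product is normalized. It suffices to show that, for $s\ne0$,
the largest eigenvalue $1-\beta$ of $A_s$ satisfies $\beta\ge\theta^2/(4P^2)$.

Let $f$ be a corresponding eigenvector with $\E|f|^2=1$. Over a uniform
directed edge,
$$
  \E\bigl(|f(u)|-|f(v)|\bigr)^2
  \le\E\bigl|f(u)-\omega^{s\zeta(u,v)}f(v)\bigr|^2=2\beta.
$$
The spectral gap gives $\Var|f|\le2\beta$. Let $f_0=f/|f|$, with $f_0=1$ where
$f=0$. Then $\E|f-f_0|^2=2-2\E|f|\le2\Var|f|\le4\beta$. By the triangle
inequality in $L^2$,
$$
  \E\bigl|f_0(u)-\omega^{s\zeta(u,v)}f_0(v)\bigr|
  \le\sqrt{2\beta}+4\sqrt\beta\le6\sqrt\beta.
$$

Cut the unit circle into $P$ equal arcs with a uniformly random offset. Number
them counterclockwise by $\Z_P$, and let $\chi(u)$ be the arc containing
$f_0(u)$. Two points at distance $t$ are separated with probability at most
$Pt/4$. So, for some offset, $\chi(u)=\chi(v)+s\zeta(u,v)$ on all but a fraction
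$2P\sqrt\beta$ of the edges. On these edges $\zeta=\partial(-s^{-1}\chi)$.
Hence $\theta\le2P\sqrt\beta$.
\end{proof}

We use the Ramanujan graphs of Lubotzky, Phillips, and Sarnak \cite{LPS}. If
$D-1\equiv1\pmod4$ is prime, there are connected $D$-regular graphs of
arbitrarily large girth in which every eigenvalue other than $1$ has absolute
value at most $2\sqrt{D-1}/D$.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Choose positive integers $a\le b$ with $g/\sigma<a/b<(1+\eta)g/\sigma$. Then
choose $0<\tau\le\eps'/2$ with
$$
  \frac ab(\sigma-\tau)\ge g,\qquad(\sigma-\tau)(1-\tau)>\eps.
$$
Put $\theta=\eps'/(2b)$, and choose $\ell$ with
$(1-\theta^2/(8P^2))^\ell\le\tau$. None of these numbers depends on $q$. For
large $q$, let $t=\lfloor q/(2a)\rfloor-\ell\ge1$.

Fix an admissible degree $D>\max\{16,\,4t/\tau,\,2\tau^{-2}\log P\}$, and let
$H$ be a graph as above with $h$ vertices. We let the girth, and hence $h$,
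tend to infinity. All asymptotic notation refers to this limit.

For $j\in[b]$, let $G_j$ be the graph on $V(H)^j$ in which two tuples are
adjacent if they are adjacent in every coordinate. Its second eigenvalue is at
most $1/2$. Deleting the last coordinate is a homomorphism
$\pi:G_j\to G_{j-1}$ that sends a uniform directed edge to a uniform directed
edge. Write $\zeta^\uparrow$ for the pullback of a labelling $\zeta$ under
$\pi$. Pulling back preserves coboundaries and relative distances.

\emph{The property.}
For each $j\in[b]$, a word contains one symbol for each edge of $G_j$. After
fixing orientations, these define a labelling $z_j$. It also contains $t$
symbols for each vertex $v$ of $G_j$, called \emph{shares}, whose sum we denote
by $\phi_j(v)$. For large $h$, the labelling $z_b$ occupies at least a fraction
$1-\tau$ of the coordinates. For a labelling $\xi$ of $H$, let $\Pi_\xi$ be
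defined by
\begin{equation}\label{eq:tower}
  z_j=z_{j-1}^\uparrow+\partial\phi_j\quad(j\in[b]),
  \qquad\text{where }z_0^\uparrow:=\xi.
\end{equation}
Our property is $\Pi=\Pi_0$, and each $\Pi_\xi$ is a coset of it.

\emph{The tester.}
Test $j$ applies the walk test on $G_j$ to $\zeta_j=z_j-z_{j-1}^\uparrow$ and
$\phi_j$, with $z_0^\uparrow=0$, and rejects if the equality fails. It makes at
most $2\ell+2t$ queries. The tester runs the tests in a uniformly random
$a$-element subset of $[b]$. It is nonadaptive and one-sided, and makes at most
$q$ queries.

Suppose that every $\zeta_j$ is within distance $\theta$ of a coboundary. Then
$z_b$ is within $b\theta$ of some coboundary $\partial\Phi$. There is a word of
$\Pi$ with $z_b=\partial\Phi$, so the input is within $b\theta+\tau\le\eps'$ of
$\Pi$. Consequently, on an $\eps'$-far input, Lemma~\ref{lem:walk} applies to
some $j$. The tester then rejects with probability at least
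$(a/b)(\sigma-\tau)\ge g$.

\emph{Distance.}
Choose $\xi$ such that, for all $\Phi,\Phi':V(H)\to\Z_P$, the equation
$\xi(u,v)+\Phi'(v)-\Phi(u)=0$ holds for at most a fraction $1/P+\tau$ of the
directed edges. Such a $\xi$ exists. Indeed, by Hoeffding's inequality over the
$Dh/2$ undirected edges, a random $\xi$ fails with probability at most
$P^{2h}e^{-\tau^2Dh}<1$.

In any word of $\Pi_\xi$, the labelling $z_b$ is the pullback of $\xi$ plus a
coboundary. Fixing the last $b-1$ coordinates of both endpoints of a directed
edge, we see that $z_b$ is nonzero on at least a fraction $\sigma-\tau$ of the
edges. So every word of $\Pi_\xi$ has more than $\eps n$ nonzero coordinates.

\emph{The structure of the sample.}
Put $p=h^{-1/(2t-1)}$. We use constants $R_{b+1}=1$ and $R_b,\dots,R_1$, chosen
in this order. A vertex of $G_j$ is \emph{pinned} if all its shares are
sampled. It is \emph{crowded} if it is pinned and another pinned vertex lies
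within distance $R_j$. Degrees are bounded, so a given vertex is crowded with
probability $O(p^{2t})$.

Let $E_j$ consist of the sampled edges of $G_j$ and, if $j<b$, of every edge
whose endpoints both lie within distance $R_{j+1}$ of $\pi(v)$ for some crowded
vertex $v$ of $G_{j+1}$. We claim that, with probability $1-o(1)$,
\begin{enumerate}[label=(\alph*)]
\item $G_1$ has no crowded vertex;
\item for every $j$, each component of $(V(G_j),E_j)$ has at most $R_j$
vertices.
\end{enumerate}
The first assertion follows from $hp^{2t}=p$.

For the second, call a vertex of $G_j$ a \emph{seed} if it lies on a sampled
edge or is the image of a crowded vertex of $G_{j+1}$. A given vertex $u$ is a
seed with probability $O(p+hp^{2t})=O(p)$. This event depends only on the edges
at $u$ and on the shares of vertices whose images lie within distance $R_{j+1}$
of $u$. Such events are therefore independent for vertices at mutual distances
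greater than $2R_{j+1}$.

Put $s=2tb$. Choose $R_j$ so large that any $R_j$ vertices of $G_j$ include $s$
at mutual distances greater than $4R_{j+1}$. Every endpoint of an edge of $E_j$
is within distance $R_{j+1}$ of a seed. Thus a component with more than $R_j$
vertices yields $s$ seeds, at mutual distances greater than $2R_{j+1}$, inside a
ball of radius $R_j+R_{j+1}$. The expected number of such configurations is
$O(h^bp^s)=O(p^b)=o(1)$. This proves (b).

\emph{Indistinguishability.}
Assume (a) and (b), and that the girth of $H$ exceeds every $R_j$. For
$j=1,\dots,b$, we choose $\phi_j$ vanishing at the pinned vertices, in such a
way that the labelling $z_j$ given by \eqref{eq:tower} vanishes on $E_j$. We
treat each component $C$ of $(V(G_j),E_j)$ separately.

If $C$ has two pinned vertices, they are crowded, and $j\ge2$ by (a). By (b),
the images of all edges of $C$ lie in $E_{j-1}$. Hence $z_{j-1}^\uparrow$
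vanishes on $C$, and we take $\phi_j=0$ on $C$.

Otherwise, $C$ has at most one pinned vertex. Its projection to the first
coordinate is connected and has fewer vertices than the girth of $H$, so it is
a tree. On a tree, $\xi$ is a coboundary. Since $z_{j-1}^\uparrow$ is the
pullback of $\xi$ plus a coboundary, it is a coboundary on $C$. Choose $\phi_j$
on $C$ to cancel it, and add a constant so that $\phi_j$ vanishes at the pinned
vertex, if there is one.

Finally, split each $\phi_j(v)$ into shares so that all sampled shares are
zero. This gives a word of $\Pi_\xi$ that vanishes on the sample. By
Lemma~\ref{lem:coset}, every sample-based $\eps$-tester has density greater
than $p\ge n^{-1/(b(2t-1))}$. As $b(2t-1)\ge bq/a-b(2\ell+3)$, this is at least
$n^{-(1+\eta)g/(\sigma q)}$ for large $q$.
\end{proof}

\subsection{Adaptivity and one-sided error}

Theorem~\ref{thm:upper} turns an adaptive one-sided tester into a two-sided
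sample-based tester. Insisting on a one-sided simulation can make $c$
exponential in $q$.

\begin{proposition}\label{prop:adaptive}
Let $q\ge3$ and $0<\delta<\eps'\le\eps<1$. There is a finite alphabet $\Sigma$
such that, for infinitely many $n$, some $\Pi\subseteq\Sigma^n$ has an adaptive
$q$-query $(\eps',0,\delta)$-tester, while every one-sided sample-based
$\eps$-tester for $\Pi$ has expected sample complexity at least
$\frac14n^{1-2^{3-q}}$.
\end{proposition}

\begin{proof}
Put $L=2^{q-2}$, choose $N$ with $L/N<\min\{\eps'-\delta,1-\eps\}$, and let
$\Sigma=[N]\cup\{*\}$. The coordinates are the vertices of the complete $k$-ary
tree of depth $L$, where $k$ is a large multiple of $N$. Label the children of
each vertex by $[N]$, using each label equally often. A word lies in $\Pi$ if
the root is not starred and, whenever a starred vertex has an unstarred parent,
the symbol of the parent is the label of that child. For any word, a uniform
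root-to-leaf path contains a vertex whose label is its parent's symbol with
probability at most $L/N$.

The tester chooses a uniform path and reads its two ends. It rejects if the
root is starred, and accepts if neither end is starred. Otherwise, it uses
binary search, with $q-2$ further queries, to find a starred vertex with an
unstarred parent, and checks that pair. Star-free words lie in $\Pi$, so in an
$\eps'$-far word at least a fraction $\eps'-1/k$ of the leaves are starred. Such
a word is rejected with probability at least $\eps'-1/k-L/N\ge\delta$.

In a word of $\Pi$, at most a fraction $L/N$ of the leaves are starred. So the
all-star word is $\eps$-far for large $k$. Let $p\le(2k)^{-2}$, and define
exposure with $D=2$. By Lemma~\ref{lem:exposed}, the root is unexposed with
probability $1-o(1)$. In that case, star all exposed vertices. Give every other
vertex the label of its exposed child if it has one, and the symbol $1$
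otherwise. This word lies in $\Pi$ and agrees with the all-star word on $W$, so
a one-sided tester must accept. Hence every one-sided tester has density
greater than $(2k)^{-2}\ge\frac14n^{-2/L}$.
\end{proof}

\end{document}
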